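\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\def\bar{\overline}

\title[Blowup for rapidly rotating convection at finite Prandtl number]
{Finite-time blowup for a rapidly rotating convection model of tall columnar structure at finite Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}
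\keywords{Rayleigh--B\'enard convection, rapid rotation, finite Prandtl number, finite-time blowup, inertial waves, Reynolds stress}
\subjclass[2020]{35B44, 35Q35, 76U05}

\begin{abstract}
We study the three-dimensional asymptotic model of rapidly rotating convection in tall columns, in the presence of a heat source. For every finite Prandtl number and every Rayleigh number, we construct a smooth solution whose velocity becomes unbounded in finite time. No external force acts in the momentum equations, and the temperature remains smooth. The heat source is $C^\infty$ up to and including the blowup time, and it can be made arbitrarily small in any prescribed $C^M$ norm. Thus the global regularity known at infinite Prandtl number fails, for the heated model, at every finite Prandtl number. The case of an identically vanishing source is not settled here.
\end{abstract}

\maketitle

\section{Introduction}
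Convection in planetary cores and in the deep ocean is strongly constrained by rotation. When the Rossby number is small, the flow organizes itself into tall, thin columns in geostrophic balance. Sprague, Julien, Knobloch and Werne \cite{SJKW} derived from the Boussinesq equations a reduced system for this regime (see also \cite{JK}), which has become a standard tool for its numerical study. With a prescribed heat source $Q$, the system reads
\begin{align}
&\frac{\partial w}{\partial t}+\mathbf u\cdot\nabla_h w+\frac{\partial\psi}{\partial z}=\frac{\Ra}{\Pra}\theta'+\Delta_h w,\label{m1}\\
&\frac{\partial\omega}{\partial t}+\mathbf u\cdot\nabla_h\omega-\frac{\partial w}{\partial z}=\Delta_h\omega,\label{m2}\\
&\frac{\partial\theta'}{\partial t}+\mathbf u\cdot\nabla_h\theta'+w\frac{\partial\bar\theta}{\partial z}=\frac1{\Pra}\Delta_h\theta'+Q,\label{m3}\\
&\frac{\partial(\bar{\theta'w})}{\partial z}=\frac1{\Pra}\frac{\partial^2\bar\theta}{\partial z^2},\label{m4}\\
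&\mathbf u=(u,v)=(-\psi_y,\psi_x),\qquad \omega=\Delta_h\psi.\label{m5}
\end{align}
All functions are periodic, with fundamental domain $\Omega=[0,2\pi L]^2\times[0,2\pi]$. Here $(\mathbf u,w)$ is the velocity, $\nabla_h$ and $\Delta_h$ act in the horizontal variables $(x,y)$, and a bar denotes the horizontal mean. The temperature is $\theta=\bar\theta+\theta'$, and $\Ra$ and $\Pra$ are the Rayleigh and Prandtl numbers. We always take $\bar Q=0$, so that no source appears in \eqref{m4}.

The system has no vertical dissipation, although the Coriolis force couples \eqref{m1} and \eqref{m2} through vertical derivatives. Its global regularity is posed as an open problem by Cao, Guo and Titi in \cite{CGT2,CGT3,CGT4}. They proved global well-posedness in three neighboring situations: after an artificial dissipation involving $\psi_{zz}$ is added to \eqref{m2} \cite{CGT2}; in the limit $\Pra\to\infty$, where the inertial terms in \eqref{m1}--\eqref{m2} disappear \cite{CGT3}; and in the same limit without thermal diffusion \cite{CGT4}. For related models of Hasegawa--Mima type, see \cite{CFT,CGT1}.

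The purpose of this paper is to show that \eqref{m1}--\eqref{m5} develops singularities for every finite $\Pra$, with a smooth and arbitrarily small heat source. We are not aware of an earlier singular solution of this system, with or without forcing. We stress that our source is not zero. The result answers the regularity question in the formulation that allows smooth forcing, as in the breakdown statements of the Navier--Stokes millennium problem, and only the temperature equation is forced. The question remains open for $Q\equiv0$.

In the literature, singularities of forced fluid equations were built from an infinite sequence of amplified layers by C\'ordoba and Mart\'inez-Zoroa \cite{CM1,CM2}, and by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}; see also \cite{ABC}. Blowup for the Navier--Stokes equations with a smooth force was obtained by OpenAI \cite{OAI}; an exposition is given by Lei and Ren \cite{LR1,LR2}. There, a collapsing self-similar vortex is sustained by the Reynolds stress of short pulses. Each pulse grows from a tiny seed by a shear instability of the type found in \cite{LS,LH} and is then destroyed by viscosity, and two families of pulses generate a cone of stresses. We borrow this idea from \cite{OAI}. The realization of a stress by oscillations, and the mollification used to avoid a loss of derivatives, come from convex integration \cite{DS}. None of these results applies to \eqref{m1}--\eqref{m5}, in which the vertical velocity transports nothing but the mean temperature and the vertical vorticity is not stretched by the flow. We use no theorem from these papers.

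Our mechanism of growth is different from those above: it is the linear focusing of inertial waves. In outline, it works as follows. Flows independent of $y$ solve a \emph{linear} dispersive equation, whatever their amplitude. Suppose that such a flow has a large shear along a moving wave front. Pulses oscillating in $y$ feed on this shear and exert a stress on the $y$-independent flow. We modulate the stress so that it emits a weak Gaussian beam of shorter wavelength. The beam leaves the region of emission and focuses, producing a new wave front with a much larger shear, and the process is repeated. The $j$-th step multiplies the horizontal wavenumber by $\lambda=j^{26}$, divides the time scale by about $\lambda^2$, and multiplies the shear by $\lambda^{27/13}$. Since the beam obeys a linear equation, the stress has to be realized only approximately, and no self-similar profile is needed. Finally, the absence of vertical diffusion allows us to trade the forces in the momentum equations for a heat source.

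Section \ref{sec-results} contains the main results, and section \ref{sec-prelim} introduces the scales and some elementary inequalities. In section \ref{sec-pulse} we realize a prescribed stress by pulses. In section \ref{sec-beam} we construct the beam and pass from one scale to the next. The proofs of the main results are completed in section \ref{sec-proof}.

\section{Main results}\label{sec-results}
We first specify the class of solutions.

\begin{definition}\label{def-sol}
We call $(\mathbf u,w,\theta',\bar\theta)$ a \emph{smooth solution} on $[0,T)$ if these functions are periodic and $C^\infty$ on $\Omega\times[0,T)$, satisfy \eqref{m1}--\eqref{m5}, and are normalized by $\bar\psi=\bar w=\bar{\theta'}=0$ and $\int_0^{2\pi}\bar\theta\,dz=0$.
\end{definition}

By periodicity, \eqref{m4} is equivalent to
\begin{align}\label{mean-temp}
\bar\theta_z=\Pra\Big(\bar{\theta'w}-\frac1{|\Omega|}\int_\Omega\theta'w\,dxdydz\Big).
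\end{align}
A smooth solution is determined by $Q$ and by the initial values of $(\mathbf u,w,\theta')$. Indeed, the terms $\psi_z$ and $w_z$ cancel in the $L^2$ estimate for the difference of two solutions, and Gr\"onwall's inequality applies.

\begin{theorem}[Blowup with a small heat source]\label{thm1}
Let $L$, $\Ra$, $\Pra\in(0,\infty)$, $M\in\mathbb N$ and $\delta>0$. There exist $T\in(0,1)$, a source $Q\in C^\infty(\Omega\times[0,T])$ with
\[
\bar Q=0,\qquad \|Q\|_{C^M(\Omega\times[0,T])}\le\delta,
\]
and a smooth solution of \eqref{m1}--\eqref{m5} on $[0,T)$ with the following properties.
\begin{enumerate}[(i)]
\item The initial temperature is zero, and the initial velocity does not depend on $y$.
\item The temperature extends to a $C^\infty$ function on $\Omega\times[0,T]$, and the kinetic energy is bounded on $[0,T)$.
\item Along a sequence $T_j\uparrow T$, and for every $\sigma<7/13$,
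\begin{align}\label{blow}
(T-T_j)^{\sigma}\|w(T_j)\|_{L^\infty(\Omega)}\to\infty,\qquad
\sup_z\int_{[0,2\pi L]^2}|w(T_j)|^2\,dxdy\to\infty .
\end{align}
In particular, $\|w(T_j)\|_{H^1(\Omega)}\to\infty$.
\end{enumerate}
\end{theorem}

The initial velocity is large. However, by (i), the same initial data generate a global smooth solution when $Q=0$, because the equations then reduce to the linear equation \eqref{shear} below. The singularity is thus triggered by an arbitrarily weak heating. If the source is not required to be small, no initial motion is needed.

\begin{theorem}[Blowup from rest]\label{thm2}
Let $L$, $\Ra$, $\Pra\in(0,\infty)$. There exist $T>0$, a source $Q\in C^\infty(\Omega\times[0,T])$ with $\bar Q=0$, and a smooth solution of \eqref{m1}--\eqref{m5} on $[0,T)$ with zero initial velocity and temperature, which satisfies (ii) and (iii) of Theorem \ref{thm1}.
\end{theorem}

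At infinite Prandtl number, a smooth source only adds terms linear in $\theta'$ to the a priori estimates of \cite{CGT3}, and it cannot cause a singularity. Theorems \ref{thm1} and \ref{thm2} therefore show that the removal of inertia is essential in that result.

\section{Preliminaries}\label{sec-prelim}
From now on $\Delta=\Delta_h$ and $J(a,b)=a_xb_y-a_yb_x$, so that $\mathbf u\cdot\nabla_h=J(\psi,\cdot)$. Until the end of subsection \ref{sub-iter} we disregard the temperature and study the forced momentum equations
\begin{align}\label{mom}
\begin{aligned}
&w_t+\alpha J(\psi,w)+\psi_z-\nu\Delta w=f,\\
&\omega_t+\alpha J(\psi,\omega)-w_z-\nu\Delta\omega=g,\qquad\omega=\Delta\psi,
\end{aligned}
\end{align}
with $\bar\psi=\bar w=0$. In the original variables, $\alpha=\nu=1$.

\subsection{Scales}
Given $k,\mu,G>0$ and a choice of origin, the \emph{$(k,\mu,G)$-variables} are obtained by measuring $x,y$ in units of $1/k$, $z$ in units of $1/(k\mu)$, $t$ in units of $1/\mu$, $w$ in units of $G/k$, and $\psi$ in units of $G/k^2$. The units of $f$ and $g$ are $G\mu/k$ and $G\mu$. In these variables \eqref{mom} holds with $\alpha=G/\mu$ and $\nu=k^2/\mu$, and the periods are $2\pi Lk$ and $2\pi k\mu$. For large integers $j$ we set
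\begin{align}\label{scales}
s_j=j^{-2},\quad k_j=((j-1)!)^{26},\quad G_j=((j-1)!)^{54},\quad \nu_j=s_j^{110},\quad \mu_j=k_j^2/\nu_j .
\end{align}
We call the $(k_j,\mu_j,G_j)$-variables the \emph{variables of level $j$}. The passage from level $j$ to level $j+1$ is carried out in the $(k_{j+1},\mu_{j+1},G_j)$-variables, which we call the \emph{working variables}. In them we abbreviate
\[
s=s_j,\qquad k=k_{j+1},\qquad\mu=\mu_{j+1},\qquad\nu=\nu_{j+1},\qquad\alpha=\eps^{-2},
\]
so that $\eps=j^{27}(j+1)^{110}/j!$. Thus $k=\eps^{-26+o(1)}$ and $\mu=k^{2+o(1)}$, and for all fixed $C,c_0>0$ and all large $j$,
\begin{align}\label{hier}
e^{-c_0/s}\le\eps^{C}\le\eps\le s^{C}.
\end{align}
We write $A\preceq B$ if $|A|\le s^{-C}B$ for all large $j$, where $C$ is independent of $j$. The constant $C$ may depend on the fixed orders of differentiation and of approximation. By \eqref{hier}, such factors are absorbed by any positive power of $\eps$.

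\begin{definition}
A smooth solution of \eqref{mom} on a time interval is \emph{$N$-controlled} (at step $j$) if, in the original variables and in space-time norms,
\[
\|(f,g)\|_{C^N}\le k^{-N},\qquad\|(\psi,w)\|_{C^m}\le k^{5(m+1)}\quad(0\le m\le N).
\]
\end{definition}

\subsection{Shear flows}
Let $\langle\cdot\rangle$ denote the average in $y$. Write $\tilde\psi=\psi-\langle\psi\rangle$, $\tilde w=w-\langle w\rangle$, and
\[
U=\langle w\rangle+i\langle\psi_x\rangle,\qquad\mathcal A=i\partial_x^{-1}\partial_z+\nu\partial_x^2 .
\]
The complex function $U(x,z,t)$ has zero mean in $x$. Integration by parts in $y$ gives $\langle J(\psi,w)\rangle=-\partial_x\langle\tilde\psi_y\tilde w\rangle$ and $\langle J(\psi,\omega)\rangle=-\partial_x^2\langle\tilde\psi_y\tilde\psi_x\rangle$. Therefore the $y$-average of \eqref{mom}, with $\langle f\rangle=\langle g\rangle=0$, is equivalent to
\begin{align}\label{meaneq}
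U_t=\mathcal AU+R_x,\qquad R=\alpha\langle\tilde\psi_y(\tilde w+i\tilde\psi_x)\rangle .
\end{align}
A \emph{free shear flow} is a solution of \eqref{mom} which is independent of $y$ and has $f=g=0$. Equivalently,
\begin{align}\label{shear}
U_t=\mathcal AU .
\end{align}
We denote the semigroup of \eqref{shear} by $S(t)$. On the mode $e^{i\xi x}$ it is a damped translation in $z$ with speed $1/|\xi|$. Hence, in the original variables, vertical supports spread with speed at most $L$.

For $U=\sum\hat U(\xi,\zeta)e^{i(\xi x+\zeta z)}$, we define the norm
\[
[U]_m=\sum(1+|\xi|+|\zeta|)^m|\hat U(\xi,\zeta)| .
\]
By the Cauchy--Schwarz inequality, with constants independent of the (large) periods,
\begin{align}\label{wiener}
C_m^{-1}\|U\|_{C^m}\le[U]_m\le C_m\|U\|_{H^{m+2}} .
\end{align}
The symbol of $\mathcal A$ is $i\zeta/\xi-\nu\xi^2$, and $|\xi|\ge1/(Lk)$. Consequently, for $t\ge0$,
\begin{align}\label{semi}
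[S(t)U]_m\le[U]_m,\quad[(S(t)-1)U_x]_m\le t[U]_{m+3},\quad[\mathcal AU]_m\le(Lk+1)[U]_{m+2}.
\end{align}
In particular, a free shear flow with $[U]_{2N+2}\preceq1$ in the working variables is $N$-controlled. Indeed, the amplitudes of $\psi$ and $w$ in the original variables are at most $k^2$, and each derivative costs at most $k^4$.

\section{Pulses and their Reynolds stress}\label{sec-pulse}
Throughout this section we use the working variables, and $j$ is large. The goal is Proposition \ref{prop-real}. It states that a stress $R$ in \eqref{meaneq} can be produced with a very small force, wherever $U_x$ is close to $1+is$.

\subsection{The amplitude equations}
Let $\mathbb D=\{Z\in\mathbb C:|Z-1-is|\le4s^{3/2}\}$. For $\iota\in\{1,2\}$, put $\beta_\iota=\frac12(1+\iota^2)^{-3/2}$. Choose $\kappa$ with
\[
\kappa/\eps\in(Lk)^{-1}\mathbb Z,\qquad|\kappa-(\beta_\iota/\nu)^{1/2}|\le1 .
\]
Then $1\le\kappa\preceq1$, and $\beta=\nu\kappa^2$ tends to $\beta_\iota$ as $j\to\infty$. For $Z=p+iq\in\mathbb D$ and $0\le\tau\le4/s$, define
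\[
\gamma=\sqrt{2p-1},\qquad h=1+q^2\tau^2,\qquad\sigma=\frac{\gamma}{2\sqrt h}-\beta h .
\]
The function $\sigma$ is strictly decreasing in $\tau$. As a function of $s\tau\in[0,4]$, it converges uniformly to a strictly decreasing function that vanishes at $s\tau=\iota$. So $\sigma$ has a unique zero $\tau_*=q^{-1}((\gamma/2\beta)^{2/3}-1)^{1/2}$, and $s\tau_*\to\iota$. The envelope
\[
P(\tau)=\exp\int_{\tau_*}^\tau\sigma\,d\tau'
\]
satisfies $P\le1$, and $P\ge c_0>0$ for $|\tau-\tau_*|\le1$. Moreover, for each fixed $\delta>0$,
\begin{align}\label{env}
P\le e^{-c_\delta/s}\quad\text{if }|s\tau-\iota|\ge\delta .
\end{align}
For integers $l\ne0$, consider the system
\begin{align}\label{ode}
b_\tau=\frac{\gamma^2}{2h}d-\beta l^2hb,\qquad d_\tau=\frac12b-\beta l^2hd .
\end{align}
Let $(b_0,d_0)$ be the solution with $l=1$ and $b_0(0)=\gamma d_0(0)=P(0)$, and set
\begin{align}\label{defI}
I_\iota(Z)=\int_0^{4/s}\Big(\frac{b_0d_0}{2h}-i\frac{q\tau d_0^2}{2h^2}\Big)d\tau .
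\end{align}

\begin{lemma}\label{lem-ode}
The following hold uniformly for $Z\in\mathbb D$.
\begin{enumerate}[(i)]
\item The propagator of \eqref{ode} from $\tau'$ to $\tau\ge\tau'$ has norm at most $CP(\tau)/P(\tau')$.
\item Each derivative of $(b_0,d_0)$ in $(p,q,\tau)$ is $\preceq P$, and each derivative of $I_\iota$ is $\preceq1$.
\item $\re I_\iota\ge c_0>0$, and $-\im I_\iota/\re I_\iota\to\iota/\sqrt{1+\iota^2}$ as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tilde d=\gamma d/\sqrt h$ and $\sigma_0=\gamma/(2\sqrt h)$. Then $1\le h\le C$, $0\le h_\tau/h\le Cs$, and
\[
b_\tau=\sigma_0\tilde d-\beta l^2hb,\qquad\tilde d_\tau=\sigma_0b-\Big(\beta l^2h+\frac{h_\tau}{2h}\Big)\tilde d .
\]
Hence $\frac{d}{d\tau}(|b|^2+|\tilde d|^2)\le2\sigma(|b|^2+|\tilde d|^2)$, which proves (i). The derivatives of $P(0)$ in $(p,q)$ are $\preceq P(0)$. Differentiating \eqref{ode} and using (i) with Duhamel's formula, we obtain (ii) by induction.

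Next, $b_0$ and $\tilde d_0$ are positive, and $(b_0+\tilde d_0)_\tau\ge(\sigma-h_\tau/2h)(b_0+\tilde d_0)$. Thus $b_0+\tilde d_0\ge2P/\sqrt h$. The ratio $r=\tilde d_0/b_0$ solves
\[
r_\tau=\sigma_0(1-r^2)-\frac{h_\tau}{2h}r,\qquad r(0)=1,
\]
so that $1-Cs\le r\le1$. It follows that $b_0d_0/h$ is comparable to $P^2$, whence $\re I_\iota\ge c_0$. Finally, $-\im I_\iota/\re I_\iota$ is the average of $rq\tau/(\gamma\sqrt h)$ with respect to the weight $b_0d_0/h$. By \eqref{env} this weight concentrates at $s\tau=\iota$, and (iii) follows.
\end{proof}

\subsection{A single pulse}
The following lemma shows that a pulse changes a shear flow by a known amount and then disappears.

\begin{lemma}\label{lem-pulse}
For every $N$ there is $r=r(N)\ge10$ such that the following holds for each fixed $n\ge r$, for $\iota\in\{1,2\}$, and for all large $j$. Let $U$ be a free shear flow for $t\ge t_0$, with $[U(t_0)]_n\preceq1$. Let $A(x,z)$ be real and smooth, with $\|A\|_{C^{n-1}}\preceq1$. Assume that $\supp A$ has diameter at most $s^{-40}$, and that $U_x(t_0)\in\mathbb D$ on $\supp A$. Set $t_1=t_0+4\eps^2/s$.

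Then there is an $N$-controlled solution of \eqref{mom} on $[t_0,t_1]$, which equals $U$ near $t_0$ and equals a free shear flow $U^+$ near $t_1$, such that
\begin{align}\label{incr}
\big[U^+(t_1)-U(t_1)-\eps^2\partial_x\big(A^2I_\iota(U_x(t_0))\big)\big]_{n-r}\preceq\eps^3 .
\end{align}
The solution differs from $U$ only at heights that can be reached from $\supp A$ with the propagation speed of $S(t)$.
\end{lemma}

\begin{proof}
\emph{Step 1. The ansatz.} Let $(\Psi,W)$ be the stream function and the vertical velocity of $U$, and write $U_x=p+iq$. Introduce
\[
\tau=\frac{t-t_0}{\eps^2},\qquad\Phi=\int_0^\tau\Psi_x(x,z,t_0+\eps^2\tau')\,d\tau',\qquad
\vt=\frac\kappa\eps\Big(y+\frac z{2\eps^2}-\Phi\Big).
\]
The unknown is a triple $X=(a,b,c)$ of real functions of $(x,z,\tau,\vt)$. They are trigonometric polynomials in $\vt$ with zero mean, supported in $\supp A$. We seek a solution with
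\begin{align}\label{ansatz}
\tilde\psi=\eps^2a,\qquad\tilde w=\eps b,\qquad\langle w\rangle+i\langle\psi_x\rangle=U+\eps^2\mathsf M .
\end{align}
These functions are periodic in $y$ by the choice of $\kappa$. They are periodic in $z$ after periodization, since $\supp A$ is much smaller than a period. The function $c$ stands for the oscillating part of the vorticity. Define
\begin{gather*}
\mathcal X=\eps\partial_x-\kappa\Phi_x\partial_\vt,\qquad\mathcal Z=\eps\partial_z-\kappa\Phi_z\partial_\vt,\\
\mathcal D=\mathcal X^2+\kappa^2\partial_\vt^2,\qquad\{a,b\}=a_xb_\vt-a_\vt b_x .
\end{gather*}
On functions of $(x,z,\tau,\vt)$, the chain rule turns
\[
\partial_t+\alpha\Psi_x\partial_y,\qquad\eps^2\Delta,\qquad\eps^3\partial_z,\qquad J(\cdot,\cdot)
\]
into
\[
\eps^{-2}\partial_\tau,\qquad\mathcal D,\qquad\tfrac\kappa2\partial_\vt+\eps^2\mathcal Z,\qquad\tfrac\kappa\eps\{\cdot,\cdot\},
\]
respectively. Averages in $y$ are averages in $\vt$. Hence the mean equation \eqref{meaneq} holds exactly if we put
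\begin{align}\label{defM}
\mathsf M(\tau)=\int_0^\tau S(\eps^2(\tau-\tau'))\,\partial_xR[X](\tau')\,d\tau',\qquad
R[X]=\kappa\langle a_\vt(b+i\mathcal Xa)\rangle .
\end{align}
Let the superscript $\circ$ denote the removal of the mean in $\vt$. Multiply the oscillating parts of the two unforced equations \eqref{mom} by $\eps$ and $\eps^2$, respectively. They become
\begin{align}
&\mathcal Da-c=0,\label{E1}\\
&b_\tau-\kappa(p-\tfrac12)a_\vt-\nu\mathcal Db+\eps^2\mathcal Za\notag\\
&\qquad+\eps\kappa\big(\{a,b\}^\circ+(\im\mathsf M)b_\vt-\eps(\re\mathsf M_x)a_\vt\big)=0,\label{E2}\\
&c_\tau-\tfrac\kappa2b_\vt-\nu\mathcal Dc-\eps^2\mathcal Zb\notag\\
&\qquad+\eps\kappa\big(\{a,c\}^\circ+(\im\mathsf M)c_\vt-(q_x+\eps^2\im\mathsf M_{xx})a_\vt\big)=0.\label{E3}
\end{align}

Let $\gamma,h,P,b_0,d_0$ be the functions of the previous subsection, evaluated at $Z=p_0+iq_0=U_x(x,z,t_0)$. Since $\partial_\tau U_x=\eps^2(iU_z+\nu U_{xxx})$, both $p-p_0$ and $\Phi_x-q_0\tau$ are $\preceq\eps^2$. So \eqref{E1}--\eqref{E3} has the form $\mathcal FX=\eps\mathcal N(X)$, where
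\[
\mathcal FX=\Big(\kappa^2ha_{\vt\vt}-c,\ \ b_\tau-\frac{\kappa\gamma^2}2a_\vt-\beta hb_{\vt\vt},\ \ c_\tau-\frac\kappa2b_\vt-\beta hc_{\vt\vt}\Big).
\]
The map $\mathcal N$ is a sum of linear, quadratic and cubic terms. It contains no $\tau$-derivative of $X$, and its values are again trigonometric polynomials with zero mean, supported in $\supp A$.

\emph{Step 2. Estimates for $\mathcal F^{-1}$ and $\mathcal N$.} We use the weighted norms
\[
\tn X_m=\max_{2m_1+m_2+m_3\le m}\ \sup\ P^{-1}\big|(k^{-1}\partial_\tau)^{m_1}\partial_x^{m_2}\partial_z^{m_3}X\big| .
\]
The degrees of all trigonometric polynomials below are bounded in terms of $N$, so derivatives in $\vt$ are harmless. Let $m\le n-10$.

On the mode $e^{il\vt}$, eliminate $a$ by means of the first component of $\mathcal F$, and put $c=i\kappa ld$. The other two components then give \eqref{ode}. Let $\mathcal TY$ be the solution of $\mathcal FX=Y$ with $b=c=0$ at $\tau=0$. By Lemma \ref{lem-ode}(i), Duhamel's formula, and induction on the number of derivatives,
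\begin{align}\label{estT}
\tn{\mathcal TY}_m\preceq\tn Y_m .
\end{align}

The coefficients of $\mathcal N$ are built from $\Phi$, $q_x$, $(p-p_0)/\eps$ and $(\Phi_x-q_0\tau)/\eps$. By \eqref{semi}, their derivatives of the type occurring in $\tn\cdot_m$ are $\preceq1$. By \eqref{wiener}, \eqref{semi} and the bound on $\supp A$, we have $[\mathsf M]_m\preceq\sup_\tau\|R[X]\|_{C^{m+3}}$. The $\tau$-derivatives of $\mathsf M$ are estimated from $\mathsf M_\tau=\eps^2\mathcal A\mathsf M+\partial_xR[X]$. Every term of $\mathcal N$ has a factor that is a derivative of $X$, and $P\le1$. Therefore
\begin{align}\label{estN}
\tn{\mathcal N(X)-\mathcal N(X')}_m\preceq\tn{X-X'}_{m+6}\quad\text{if }\tn X_{m+6}+\tn{X'}_{m+6}\preceq1 .
\end{align}
The same estimate holds without the weight $P^{-1}$.

\emph{Step 3. Iteration.} The triple
\[
X^0=A\Big(\frac{d_0}{\kappa h}\sin\vt,\ b_0\cos\vt,\ -\kappa d_0\sin\vt\Big)
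\]
solves $\mathcal FX^0=0$, and $\tn{X^0}_{n-1}\preceq1$ by Lemma \ref{lem-ode}(ii). Define $X^{l+1}=X^0+\eps\mathcal T\mathcal N(X^l)$. By \eqref{estT}--\eqref{estN} and induction,
\[
\tn{X^{l+1}-X^l}_{n-10(l+1)}\preceq\eps^{l+1},\qquad
\tn{\mathcal FX^l-\eps\mathcal N(X^l)}_{n-10(l+1)}\preceq\eps^{l+1}.
\]
Fix $l=200(N+2)$ and $r=10(l+1)+2N+20$. Take $\zeta\in C_c^\infty(0,4)$ with $\zeta=1$ on $[\frac12,3]$, and set $X=\zeta(s\tau)X^l$. By \eqref{env}, the unweighted norms of $X-X^l$ are $\preceq e^{-c_0/s}$. By \eqref{hier}, the residuals $E_1,E_2,E_3$ of $X$ in \eqref{E1}--\eqref{E3} are still $\preceq\eps^{l+1}$, in the unweighted norm of order $n-10(l+1)-6$.

\emph{Step 4. Conclusion.} Define $(\psi,w)$ by \eqref{ansatz}--\eqref{defM}, and define $(f,g)$ by \eqref{mom}. Then $f=E_2/\eps$. The oscillating part of the true vorticity is $c+E_1$, so
\[
\eps^2g=E_3+\partial_\tau E_1-\nu\mathcal DE_1+\eps\kappa\big(\{a,E_1\}^\circ+(\im\mathsf M)\partial_\vt E_1\big).
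\]
In the original variables, each derivative costs at most $k^4$, and the units of $f$ and $g$ are at most $k^5$. The forces are therefore bounded in $C^N$ by $k^{4N+7}\eps^{l-1}$, which is at most $k^{-N}$ because $k\le\eps^{-27}$. The bounds on $(\psi,w)$ follow in the same way, and the solution is $N$-controlled.

Near both endpoints $X=0$, so the solution is a free shear flow there. Finally, $X-X^0\preceq\eps$ implies
\[
R[X]=A^2\Big(\frac{b_0d_0}{2h}-i\frac{q_0\tau d_0^2}{2h^2}\Big)+R',\qquad\|R'\|_{C^{n-r+5}}\preceq\eps .
\]
We insert this in \eqref{defM} and remove $S$ by the second inequality in \eqref{semi}. In view of \eqref{defI}, this gives \eqref{incr}. The statement on supports is clear from \eqref{defM}.
\end{proof}

\subsection{Realization of a prescribed stress}
Set $c_*=1-\frac45i$. The number $\frac45$ lies strictly between the two limits $1/\sqrt2$ and $2/\sqrt5$ in Lemma \ref{lem-ode}(iii).

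\begin{proposition}\label{prop-real}
For every $N$ there is $n(N)$ such that the following holds for each fixed $n\ge n(N)$ and all large $j$. Let $0<t_+-t_-\le s^{-40}$, and let
\[
R=s^{12}\chi^2(c_*+\rho).
\]
Here $\chi(x,z,t)$ is real and smooth, and its support has diameter at most $s^{-40}$ and lies in $\{t_-<t<t_+-1\}$. On $\supp\chi$, assume that $|\rho|\le Cs$ and that each derivative of $\chi$ and $\rho$ is bounded independently of $j$. Let $U^\flat$ solve $U^\flat_t=\mathcal AU^\flat+R_x$ on $[t_-,t_+]$, with
\begin{align}\label{hyp}
[U^\flat(t)]_n\le s^{-70},\qquad|U^\flat_x-1-is|\le2s^{3/2}\ \text{ on }\supp\chi .
\end{align}
Then there is an $N$-controlled solution of \eqref{mom} on $[t_-,t_+]$, which is a free shear flow $U$ near both endpoints, such that
\[
U(t_-)=U^\flat(t_-),\qquad[U(t_+)-U^\flat(t_+)]_{n+1}\le\eps^{1/2}.
\]
It differs from $S(t-t_-)U^\flat(t_-)$ only at heights that can be reached from the $1$-neighborhood of $\supp\chi$ with the propagation speed of $S(t)$.
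\end{proposition}

\begin{proof}
Let $\ell=9\eps^2/s$ and $t_l=t_-+l\ell$. We construct the solution on the successive intervals $[t_l,t_{l+1}]$, so that it is a free shear flow $U$ near each $t_l$, and
\begin{align}\label{induct}
[U(t_l)-U^\flat(t_l)]_{n+1}\le l\eps^{8/3}.
\end{align}
Once $t_l\ge t_+-1$, we let $U$ evolve freely. The number of steps is $\preceq\eps^{-2}$, so the right-hand side of \eqref{induct} never exceeds $\eps^{1/2}$. In particular, \eqref{induct} implies that $[U(t_l)]_n\le2s^{-70}$, and that $Z=U_x(t_l)$ satisfies $|Z-1-is|\le3s^{3/2}$ on $\supp\chi(t_l)$. All the estimates below are therefore uniform in $l$.

\emph{Step 1. Two pulses.} On $\supp\chi(t_l)$, let $B_1,B_2$ be the real functions defined by
\[
B_1I_1(Z)+B_2I_2(Z)=9s^{11}(c_*+\rho(t_l)).
\]
By Lemma \ref{lem-ode} and the choice of $c_*$, the determinant of this system is bounded away from zero, the $B_\iota$ are positive, and $B_\iota+B_\iota^{-1}\preceq1$. Hence the amplitudes $A_\iota=\chi(t_l)\sqrt{B_\iota}$ are smooth, with $\|A_\iota\|_{C^{n-1}}\preceq1$, and
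\[
\eps^2\big(A_1^2I_1(Z)+A_2^2I_2(Z)\big)=\ell R(t_l).
\]
Apply Lemma \ref{lem-pulse} at time $t_l$, with $\iota=1$ and amplitude $A_1$. At the end of this pulse, $U_x-Z\preceq\eps^2$ in $C^{n-r-3}$. So we can apply the lemma again, with $\iota=2$, amplitude $A_2$, and $n-r$ in place of $n$. At time $t'=t_l+8\eps^2/s$, by \eqref{incr} and \eqref{semi},
\[
U(t')=S(t'-t_l)U(t_l)+\ell R_x(t_l)+e,\qquad[e]_{n-2r}\preceq\eps^3 .
\]

\emph{Step 2. Recovering the lost derivatives.} Let $e_\delta$ be the mollification of $e$ at the scale $\delta=\eps^{1/(8r+4)}$. We use a smooth kernel supported in the unit disc, whose moments of orders $1,\dots,n$ vanish. Then
\[
[e_\delta]_{n+1}\preceq\delta^{-2r-1}\eps^3=\eps^{11/4},\qquad[e-e_\delta]_{2N+2}\preceq\delta^{\,n-2r-2N-2}.
\]
Since $r$ depends only on $N$, we can choose $n(N)$ so large that the last quantity is at most $k^{-6N-10}$. On $[t',t_{l+1}]$, we take the $y$-independent flow
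\[
U(t)=S(t-t')\big(U(t')-\zeta_1(t)(e-e_\delta)\big).
\]
Here $\zeta_1$ is a rescaled smooth step, equal to $0$ near $t'$ and to $1$ near $t_{l+1}$. This flow solves \eqref{mom} with $f=\re H$ and $g=\im H_x$, where $H=-\zeta_1'S(t-t')(e-e_\delta)$. It is $N$-controlled.

\emph{Step 3. Comparison.} We have obtained
\[
U(t_{l+1})=S(\ell)U(t_l)+S(t_{l+1}-t')\big(\ell R_x(t_l)+e_\delta\big).
\]
By \eqref{semi} and the smoothness of $R$,
\[
\Big[\ell S(t_{l+1}-t')R_x(t_l)-\int_{t_l}^{t_{l+1}}S(t_{l+1}-t)R_x(t)\,dt\Big]_{n+1}\preceq\ell^2\preceq\eps^4 .
\]
Since $S(\ell)$ is a contraction, \eqref{induct} follows for $l+1$. The error $e$ is generated within one step from $\supp\chi(t_l)$ and is mollified only once, which gives the statement on supports.
\end{proof}

\section{Focusing of inertial waves}\label{sec-beam}

\subsection{A Gaussian beam}
If $U=Y_{xx}$, then
\begin{align}\label{pot}
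U_t-\mathcal AU=\partial_x\big(Y_{xt}-iY_z-\nu Y_{xxx}\big).
\end{align}
In the variables $x\pm t$, the equation $Y_{xt}=iY_z$ is a hyperbolic Schr\"odinger equation, with $z$ in the role of time. The function
\[
\mathcal G_a(\xi,z)=(1+4iaz)^{-1/2}\exp\Big(-\frac{a\xi^2}{1+4iaz}\Big)
\]
solves $\partial_z\mathcal G_a=i\partial_\xi^2\mathcal G_a$. Hence
\begin{align}\label{beam}
F_j=e^{i(x+z+t)}\,\mathcal G_{a_1}(x+t+2z,-z)\,\mathcal G_{a_2}(x-t,z),\qquad a_1=s_j^2,\quad a_2=s_j^{14},
\end{align}
satisfies $\partial_x\partial_tF_j=i\partial_zF_j$. The beam $F_j$ has its focus at the origin. There it has a long wave front, along which we define the set
\[
\mathcal P_j=\{|x+t-s_j|\le2s_j^2,\ |z|\le s_j^2,\ |t|\le s_j^{-6}\}.
\]
Put $s=s_j$ and $\Lambda=s^{-37}$. We call a function \emph{negligible} on a set if each of its derivatives is $O(e^{-1/s})$ there.

\begin{lemma}\label{lem-beam}
Let $F$ be either $F_j$ or $F_{j+1}$.
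\begin{enumerate}[(i)]
\item Each derivative of $F$ is $O(1)$ everywhere, and $O(s^{29})$ for $|z|\ge\Lambda/2$.
\item For $|z|\le8\Lambda$, $F$ is negligible outside
\[
\mathcal C=\{|x+t+2z|\le\Lambda/10,\ |x-t|\le s^{-31}/4\}.
\]
\item For $|t|\le s^{-7}$, $F$ is negligible outside the square $|x|,|z|\le s^{-8}$.
\item On $\mathcal P_j$, we have $i\partial_x^3F_j=1+is_j+O(s_j^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d_\iota=|1+4ia_\iota z|$. Differentiating \eqref{beam}, we see that each derivative of $F$ is bounded by a constant times
\[
(d_1d_2)^{-1/2}\exp\Big(-\frac{a_1(x+t+2z)^2}{2d_1^2}-\frac{a_2(x-t)^2}{2d_2^2}\Big).
\]
For $|z|\ge\Lambda/2$ we have $d_1d_2\ge c_0s^{16}\Lambda^2=c_0s^{-58}$, which proves (i). For $|z|\le8\Lambda$ we have $d_1\le Cs^2\Lambda$ and $d_2\le Cs^{-23}$. So, outside $\mathcal C$, one of the two terms in the exponent has size at least $c_0s^{-2}$, which proves (ii).

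In (iii), suppose first that $|z|\ge s^{-8}$. Then $|x-t|\ge|z|/2$ or $|x+t+2z|\ge|z|$, and in either case we use
\[
a_\iota z^2/d_\iota^2\ge\tfrac1{17}\min(a_\iota z^2,1/a_\iota)\ge c_0s^{-2}.
\]
If $|z|\le s^{-8}\le|x|$, then $d_2\le2$ and $a_2(x-t)^2\ge c_0s^{-2}$.

Finally, on $\mathcal P_j$ we have $x+t+2z=O(s)$ and $|x-t|\le3s^{-6}$. Both Gaussian factors are then $1+O(s^2)$, and their first three derivatives in $x$ are $O(s^2)$. Since $x+z+t=s+O(s^2)$, (iv) follows.
\end{proof}

Fix $\chi_0\in C_c^\infty(-2,2)$ with $\chi_0=1$ on $[-1,1]$, and let $\Theta=\chi_0(x/4\Lambda)\chi_0(z/4\Lambda)$. If $|t|\le2\Lambda$, then $|x|,|z|\le3\Lambda$ on $\mathcal C$. Hence, for these times, the terms produced by differentiating $\Theta$ in $\Theta F$ are negligible. The support of $\Theta$ is much smaller than the periods, so we regard $\Theta F$ as a periodic function.

\subsection{Passage to the next scale}
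\begin{definition}
A free shear flow is \emph{$j$-admissible} if, in the variables of level $j$ with some origin, it is defined for $t\ge-s_j^{-6}$ and
\[
|U_x-1-is_j|\le s_j^{3/2}\quad\text{on }\mathcal P_j .
\]
We call $t=-s_j^{-6}$ its initial time, and we write $\Sigma_m(U)=[U(-s_j^{-6})]_m$.
\end{definition}

Such flows exist. In the variables of level $j$, take the free shear flow that equals $\partial_x^2(i\Theta F_j)$ at $t=-s^{-6}$. By \eqref{wiener} and Lemma \ref{lem-beam}(iii), $[\Theta F_j]_m\le C_ms^{-8}$ for $|t|\le s^{-6}$. By \eqref{pot} and \eqref{semi}, the flow differs from $\partial_x^2(i\Theta F_j)$ on this time interval by $O(\nu_js^{-14})$ in each norm $[\cdot]_m$. So, by Lemma \ref{lem-beam}(iv), it is $j$-admissible for large $j$, and
\begin{align}\label{start}
\Sigma_m\le C_ms_j^{-8}\quad\text{for every }m .
\end{align}

\begin{proposition}\label{prop-step}
Let $n\ge n(N)$. There is $j(N,n)$ such that the following holds for $j\ge j(N,n)$. Let $U_j$ be $j$-admissible, with $\Sigma_n(U_j)\le s_j^{-9}$. Then there are a $(j+1)$-admissible flow $U_{j+1}$ and an $N$-controlled solution of \eqref{mom}, defined between the initial times of $U_j$ and $U_{j+1}$, which equals $U_j$ near the first time and $U_{j+1}$ near the second. In the original variables, the length of this time interval lies between $\Lambda/\mu_{j+1}$ and $2\Lambda/\mu_{j+1}$. Moreover,
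\begin{align}\label{size}
\Sigma_m(U_{j+1})\le s_j^{14}\,\Sigma_m(U_j)+C_ms_j^{-8}\quad\text{for }m=n,\,n+1 .
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. Coordinates.} By \eqref{scales}, for large $j$,
\[
\lambda=\frac{k_{j+1}}{k_j}=s^{-13},\qquad\Gamma=\frac{G_{j+1}}{G_j}=s^{-27},\qquad D=\frac{\mu_{j+1}}{\mu_j}\in[s^{-26},2s^{-26}].
\]
Let $(x',z',t')$ be the coordinates of level $j$ in which $U_j$ is admissible. We choose the origin of the working variables so that
\[
x'=\frac{x+\Lambda}\lambda,\qquad z'=\frac{z-\Lambda}{\lambda D},\qquad t'=\frac{t+\Lambda}D .
\]
The variables of level $j+1$ will have the same coordinates $(x,z,t)$, with $U$ divided by $\Gamma$. The time interval is $[t_-,t_+]$, where
\[
t_-=-\Lambda-s^{-6}D,\qquad t_+=-s_{j+1}^{-6}.
\]
In the working variables, the given flow is $U^{\rm old}=\lambda U_j(x',z',t')$. Thus $U^{\rm old}_x=\partial_{x'}U_j$, and for $t\ge t_-$,
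\begin{align}\label{old}
[U^{\rm old}]_m\le s^{-13}\Sigma_m(U_j),\qquad|U^{\rm old}_x|\le\Sigma_1(U_j)\le s^{-9}.
\end{align}

\emph{Step 2. The emitting stress.} Let $\varrho=s^{-2}(x'+t'-s)$. This is an affine function with $\varrho_x=s^{11}$ and $0<\varrho_t\le s^{24}$. Let $H=H_0(\varrho)$, where $H_0$ is smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. With $F=F_{j+1}$, define
\begin{align*}
&Y=i\Gamma\Theta HF,\qquad\chi=\chi_0(\varrho)\,\chi_0\big(s^{31}(t+\Lambda)\big)\,\chi_0\big(8(z-\Lambda)/\Lambda\big),\\
&K=i\Gamma(H_xF_t+H_tF_x+H_{xt}F),\qquad R=\chi^2(s^{12}c_*+K).
\end{align*}
Thus $Y$ is the part of the beam that has crossed the old wave front. We check four facts.

(a) \emph{The support of $\chi$ lies in $\mathcal P_j$.} Indeed, on $\supp\chi$ we have $|x'+t'-s|\le2s^2$, $|z'|\le\Lambda/(4\lambda D)\le s^2$, and $|t'|\le2s^{-5}$. Also $t_-<t<t_+-1$ there.

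(b) \emph{On $\supp\chi$, each derivative of $Y$ is $O(s^2)$, and each derivative of $K$ is $O(s^{13})$.} This follows from Lemma \ref{lem-beam}(i), since $z\ge3\Lambda/4$ there and $\Gamma s^{29}=s^2$. In particular, $R$ has the form required in Proposition \ref{prop-real}, with $\rho=s^{-12}K$.

(c) \emph{$Y_{xt}-iY_z-\chi^2K$ is negligible for $|t|\le2\Lambda$.} Since $F_{xt}=iF_z$, we have $Y_{xt}-iY_z=\Theta K$ up to negligible terms. By Lemma \ref{lem-beam}(ii), it suffices to see that $\chi=\Theta=1$ on $\mathcal C\cap\{|\varrho|\le1\}$. On this set,
\[
|x+\Lambda|\le2s\lambda+|t+\Lambda|/\lambda,\qquad|x-t|\le s^{-31}/4 .
\]
Hence $|t+\Lambda|$ and $|x+\Lambda|$ are at most $s^{-31}/2$, and then $|z-\Lambda|\le\Lambda/8$, as required.

(d) \emph{$Y$ is negligible at $t=t_-$, and $H=\Theta=1$ near $\mathcal P_{j+1}$.} At $t=t_-$ we have $t+\Lambda\le-s^{-32}$. So on $\mathcal C$ both $x+\Lambda$ and $t+\Lambda$ are negative, and $H=0$. The second assertion holds because $|x|,|t|\le s^{-7}$ on $\mathcal P_{j+1}$.

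\emph{Step 3. The response.} Let $U^\flat$ solve $U^\flat_t=\mathcal AU^\flat+R_x$ with $U^\flat(t_-)=U^{\rm old}(t_-)$, and write
\[
U^\flat=U^{\rm old}+Y_{xx}+U^{\rm rem}.
\]
By \eqref{pot}, (c) and (d), the initial value of $U^{\rm rem}$ is negligible, and
\[
U^{\rm rem}_t-\mathcal AU^{\rm rem}=s^{12}c_*\partial_x(\chi^2)+\nu Y_{xxxx}+\text{a negligible term}.
\]
The negligible terms are supported in $\supp\Theta$, so by \eqref{wiener} they are smaller than any power of $s$ in each norm $[\cdot]_m$. Also by \eqref{wiener},
\begin{align}\label{Ybound}
[Y]_m\le C_m\Gamma\Lambda=C_ms^{-64}.
\end{align}
Since $\nu\le s^{110}$, the viscous term contributes $O(s^9)$ to $[U^{\rm rem}]_m$ during the time $2\Lambda$. At each time, $\chi^2$ is a product of dilated bump functions of $x$ and of $z$, so $[\partial_x^l(\chi^2)]_m\le C_{l,m}s^{11l}$. It vanishes outside a time interval of length $4s^{-31}$. Duhamel's formula and \eqref{semi} give, for $t_-\le t\le s^{-7}$,
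\begin{align}\label{rem}
[U^{\rm rem}]_m\le C_ms^{12+11-31}=C_ms^{-8},\qquad[U^{\rm rem}_x]_m\le C_ms^{12+22-31}=C_ms^3 .
\end{align}

\emph{Step 4. Conclusion.} By \eqref{old}, \eqref{Ybound} and \eqref{rem}, we have $[U^\flat]_n\le s^{-70}$. By (a), (b) and \eqref{rem}, on $\supp\chi$,
\[
|U^\flat_x-1-is|\le s^{3/2}+Cs^2\le2s^{3/2}.
\]
So Proposition \ref{prop-real} applies. Continue the resulting solution as a free shear flow $U$ for $t\ge t_+$, and let $U_{j+1}=U/\Gamma$. Since $R=0$ for $t\ge t_+$, we have $[U-U^\flat]_{n+1}\le\eps^{1/2}$ for these times. On $\mathcal P_{j+1}$, by (d), \eqref{old}, \eqref{rem} and Lemma \ref{lem-beam}(iv),
\[
\partial_xU_{j+1}=i\partial_x^3F_{j+1}+O(s^{18})=1+is_{j+1}+O(s_{j+1}^2).
\]
Hence $U_{j+1}$ is $(j+1)$-admissible. Finally, Lemma \ref{lem-beam}(iii) and \eqref{wiener} give $[Y(t_+)]_m\le C_m\Gamma s^{-8}$. Together with \eqref{old} and \eqref{rem}, this proves \eqref{size}.
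\end{proof}

\section{Construction of the singular solution}\label{sec-proof}
We return to the original variables, so that $\alpha=\nu=1$ in \eqref{mom}. A smooth function is called \emph{flat} if each of its space-time derivatives is $O((T-t)^a)$ as $t\uparrow T$, for every $a>0$. A flat function extends smoothly to $t=T$.

\subsection{Blowup for the forced momentum equations}\label{sub-iter}

\begin{proposition}\label{prop-mom}
Let $N_0\in\mathbb N$. For every sufficiently large $j_0$, there exist times $0=T_{j_0}<T_{j_0+1}<\cdots\uparrow T$, integers $N_j\ge N_0$ with $N_j\to\infty$, and a smooth solution $(\psi_0,w_0,f,g)$ of \eqref{mom} on $[0,T)$, such that:
\begin{enumerate}[(i)]
\item it is $N_j$-controlled on $[T_j,T_{j+1}]$, and it is a free shear flow near each $T_j$;
\item $T-T_j=(1+o(1))(T_{j+1}-T_j)=k_j^{-2+o(1)}$ as $j\to\infty$;
\item it is supported in $|z|\le1$ (modulo $2\pi$);
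\item at time $T_j$ and at some height, $\partial_xw_0\ge G_j/2$ on an interval in $x$ of length $4s_j^2/k_j$.
\end{enumerate}
In particular, $f$ and $g$ are flat, and each derivative of $(\psi_0,w_0)$ is bounded by a negative power of $T-t$.
\end{proposition}

\begin{proof}
Start with $N=N_0$, $n=n(N_0)$, and the $j_0$-admissible flow satisfying \eqref{start}, centered at $z=0$. Apply Proposition \ref{prop-step} repeatedly, and let $T_j$ be the initial time of $U_j$. As long as $(N,n)$ is kept fixed, \eqref{size} preserves the bound $\Sigma_n(U_j)\le s_j^{-9}$.

Since $\Sigma_{n+1}(U_j)$ is finite, \eqref{size} also gives $\Sigma_{n+1}(U_j)\le s_j^{-9}$ after finitely many steps. When this has happened and $j\ge j(N,n+1)$, we replace $n$ by $n+1$. When $n\ge n(N+1)$ and $j\ge j(N+1,n)$, we replace $N$ by $N+1$. We give the second replacement priority, waiting for it whenever $n\ge n(N+1)$. Both indices then increase infinitely often, which proves (i). The pieces join smoothly, since they are the same free shear flow near each $T_j$.

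Property (ii) follows from the bounds on the length of a step. At step $j$, the origin and the support of $\chi$ are displaced vertically by $O(\Lambda/(k_{j+1}\mu_{j+1}))$ from the previous origin. The sum of these displacements, the height of the initial support, and $LT$ all tend to $0$ as $j_0\to\infty$. This gives (iii). Property (iv) is the admissibility of $U_j$ at its initial time. The last statement follows from (i) and (ii).
\end{proof}

It remains to replace $f$ and $g$ by a heat source. For this we use the part of the domain where $(\psi_0,w_0)$ vanishes. We take $z\in[-1,2\pi-1]$.

\subsection{Removing the force from the vorticity equation}
Choose $\eta_1\in C_c^\infty(2,3)$ with $\int\eta_1\,dz=1$, and put $m_1=\int\eta_1^2\,dz$. Let $\phi(x,y,t)$, with $\bar\phi=0$, solve
\begin{align}\label{NS2}
\Delta\phi_t+m_1J(\phi,\Delta\phi)-\Delta^2\phi=-\int_0^{2\pi}g\,dz,\qquad\phi(0)=0 .
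\end{align}
Up to a constant factor in the unknown, this is the periodic two-dimensional Navier--Stokes equation. Its force has zero mean and is smooth on $[0,T]$, so it has a unique solution that is smooth on $[0,T]$ (see, e.g., \cite{Temam}). Define
\[
\psi_1=\eta_1\phi,\qquad g_1=g+\eta_1(\Delta\phi_t-\Delta^2\phi)+\eta_1^2J(\phi,\Delta\phi),\qquad w_1=\int_{-1}^zg_1\,dz'.
\]
By \eqref{NS2}, $g_1$ has zero integral in $z$. Hence $w_1$ is periodic and supported in $[-1,3]$, and $\bar{w_1}=0$. The functions $\psi_0$ and $\psi_1$ have disjoint supports. It follows that $(\psi_0+\psi_1,w_0+w_1)$ solves \eqref{mom} with no force in the second equation, and with the force
\[
f_1=f+\partial_tw_1+J(\psi_0+\psi_1,w_1)+\partial_z\psi_1-\Delta w_1
\]
in the first. For $z<2$, the functions $w_1$ and $f_1$ are flat. For $z>1$, all the functions involved are smooth up to $t=T$. Thus $f_1$ is smooth on $\Omega\times[0,T]$, and
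\[
\mathcal W(t)=\int_\Omega f_1(w_0+w_1)\,dxdydz
\]
is smooth on $[0,T]$.

\subsection{Cancelling the mean heat flux}
The last term in \eqref{mean-temp} is nonlocal in $z$, and in \eqref{m3} it multiplies the singular function $w$. We therefore make it vanish near $T$. Choose $0\not\equiv\eta_2\in C_c^\infty(4,5)$. For a smooth function $A(t)$, put $B=A'+L^{-2}A$ and
\[
\psi_2=A\,\eta_2'(z)\cos\frac xL,\qquad w_2=-L^{-2}B\,\eta_2(z)\cos\frac xL .
\]
This pair solves \eqref{mom} with no force in the second equation, and with the force $f_2=\partial_tw_2+\partial_z\psi_2-\Delta w_2$ in the first. Its energy identity reads
\[
\int_\Omega f_2w_2\,dxdydz=\frac12E'+L^{-2}E,
\]
where
\[
E=\|\nabla_h\psi_2\|_{L^2}^2+\|w_2\|_{L^2}^2=c_1A^2+c_2B^2
\]
with fixed constants $c_1,c_2>0$. Given $e_0>0$, solve backward from $T$ the ordinary differential equations
\begin{align}\label{odeA}
\begin{aligned}
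&\tfrac12E'+L^{-2}E=-\mathcal W,&&E(T)=e_0,\\
&A'+L^{-2}A=\big((E-c_1A^2)/c_2\big)^{1/2},&&A(T)=0 .
\end{aligned}
\end{align}
They have a smooth solution near $T$. We multiply $A$ by a cutoff in time, equal to $1$ near $T$, to obtain a smooth function on $[0,T]$ that vanishes near $t=0$.

\subsection{The temperature and the heat source}
Set
\[
\psi=\psi_0+\psi_1+\psi_2,\qquad w=w_0+w_1+w_2,\qquad\theta'=\frac{\Pra}{\Ra}(f_1+f_2).
\]
Since the support of $(\psi_2,w_2)$ is disjoint from the others, \eqref{m1} and \eqref{m2} hold, and $\bar{\theta'}=0$. Define $\bar\theta$ by \eqref{mean-temp} and $Q$ by \eqref{m3}. Then $\bar Q=0$, and we have a smooth solution on $[0,T)$.

By \eqref{odeA}, $\int_\Omega\theta'w\,dxdydz=0$ for $t$ near $T$. For these times,
\[
Q=\theta'_t+J(\psi,\theta')+\Pra\,w\,\bar{\theta'w}-\frac1{\Pra}\Delta\theta'.
\]
Near the slab $|z|\le1$, the function $\theta'$ is flat, while the derivatives of $\psi$ and $w$ grow at most like powers of $1/(T-t)$. So $Q$ and $\bar\theta_z$ are flat there. Away from this slab, all the functions are smooth up to $t=T$. Hence $Q$, $\theta'$ and $\bar\theta$ are smooth on $\Omega\times[0,T]$. The kinetic energy is bounded, because $\theta'$ is bounded and
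\[
\frac12\frac d{dt}\|(\mathbf u,w)\|_{L^2}^2+\|\nabla_h(\mathbf u,w)\|_{L^2}^2=\frac{\Ra}{\Pra}\int_\Omega\theta'w\,dxdydz .
\]

Finally, $w-w_0$ is bounded, and $G_j=k_j^{27/13}$. By Proposition \ref{prop-mom}(iv),
\[
\|w_0(T_j)\|_{L^\infty}\ge\frac{s_j^2G_j}{k_j}=k_j^{14/13+o(1)},\qquad
\sup_z\int|w_0(T_j)|^2\,dxdy\ge\frac{c_0s_j^6G_j^2}{k_j^3}=k_j^{15/13+o(1)}.
\]
Since $T-T_j=k_j^{-2+o(1)}$, this proves \eqref{blow}. The second quantity in \eqref{blow} is at most $C\|w\|_{H^1(\Omega)}^2$, by the one-dimensional Sobolev inequality in $z$. Thus (ii) and (iii) of Theorem \ref{thm1} hold.

\subsection{Proof of Theorem \ref{thm1}}
Near $t=0$, the functions $f$, $g$, $\phi$ and $A$ vanish, which gives (i). It remains to make $Q$ small. Take $N_0=100(M+20)$, write $k=k_{j_0+1}$, and let $j_0\to\infty$. The constants below do not depend on $j_0$. By Proposition \ref{prop-mom}, we have $T\to0$, $T\ge k^{-3}$, and $T_{j_0+1}\ge T/2$.

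The forces $f$ and $g$ are $O(k^{-N_0})$ in $C^{N_0}$. The usual energy estimates for \eqref{NS2} then show that $\psi_1$ and $w_1$ are $O(k^{-N_0})$ in $C^{M+15}$. On $[T_j,T_{j+1}]$ and for $|z|\le1$, the functions $f$ and $w_1$ are $O(k_{j+1}^{-N_0})$ in $C^{N_0}$. There, each derivative of $(\psi_0,w_0)$ of order at most $M+15$ is bounded by $k_{j+1}^{5(M+16)}$. Therefore the functions
\[
f_1,\qquad J(\psi,f_1),\qquad w\,\bar{f_1(w_0+w_1)},\qquad\mathcal W
\]
receive contributions $O(k^{-N_0/2})$ in $C^{M+10}$ from the slab $|z|\le1$. Outside the slab, $f_1$ is $O(k^{-N_0})$ in $C^{M+10}$.

Choose $e_0=k^{-N_0/4}$. Then $\mathcal W/e_0\to0$ in $C^{M+10}$. For large $j_0$, the solution of \eqref{odeA} exists on all of $[0,T]$, and $A/\sqrt{e_0}$ is bounded in $C^{M+10}$. Take the cutoff to be a fixed function of $t/T$, equal to $1$ on $[T/2,T]$. After the cutoff,
\[
\|A\|_{C^{M+10}}=O\big(k^{-N_0/8+3(M+10)}\big)\to0 .
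\]
The integral $\int_\Omega\theta'w\,dxdydz$ vanishes for $t\ge T/2$, and it is $O(k^{-N_0/4+6(M+10)})$ in $C^M$. For $t\le T/2\le T_{j_0+1}$, we have $w=O(k^{5(M+1)})$ in $C^M$. So the product of this integral with $w$ also tends to $0$ in $C^M$. These estimates cover every term of $Q$, and $\|Q\|_{C^M}\le\delta$ for large $j_0$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Extend $(\psi_0,w_0)$ to a smooth pair on $[-1,T)$ that vanishes near $t=-1$. Using a linear extension operator in $t$, we preserve the support in $z$ and the zero horizontal means. For $t<0$, define $f$ and $g$ by \eqref{mom}. Now repeat the construction of $\phi$, $A$, $\theta'$ and $Q$ on $[-1,T]$, with $\phi(-1)=0$ and $e_0=1$. No smallness was used in that construction. The resulting solution vanishes near $t=-1$ and satisfies (ii) and (iii) of Theorem \ref{thm1}. A translation in time completes the proof. \qed

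\begin{remark}
Theorem \ref{thm2} also holds in a layer heated from below, where $\bar\theta_z$ in \eqref{m3} is replaced by $\bar\theta_z-1$, and $w=\bar\theta=0$ on the walls. It suffices to add the constant $\Ra|\Omega|/\Pra^2$ to $\mathcal W$ in \eqref{odeA}, and to place the walls at $z=5.1-2\pi$ and $z=5.1$, near which the velocity vanishes. Both theorems hold as well for the variant of \eqref{m3} considered in \cite{CGT2}, in which $\bar\theta_z$ is replaced by a multiple of $\bar{\theta'w}$. In that case one can take $A=0$.
\end{remark}

\end{document}
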